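\documentclass[10pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corr}[theorem]{Corollary}
\newtheorem{prob}[theorem]{Problem}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{{\mathbb C}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Pp}{{\mathbb P}}
\newcommand{\calo}{{\mathcal O}}
\newcommand{\M}{{\mathfrak M}}
\newcommand{\g}{{\mathfrak g}}
\newcommand{\p}{{\mathfrak p}}
\newcommand{\A}{{\mathcal A}}
\newcommand{\F}{{\mathcal F}}
\newcommand{\N}{{\mathcal N}}
\newcommand{\V}{{\mathcal V}}
\newcommand{\PP}{{\mathcal P}}
\newcommand{\wh}{\widehat}
\newcommand{\wt}{\widetilde}
\newcommand{\om}{\omega}
\newcommand{\eps}{\varepsilon}
\newcommand{\git}{/\!\!/}
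\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\Lie}{\operatorname{Lie}}
\newcommand{\Ker}{\operatorname{Ker}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\gr}{\operatorname{gr}}

\title{Complete integrability of quiver varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
{\footnotesize We show that every Nakajima quiver variety is a completely
integrable system. There is no restriction on the quiver, on the dimension
vector, or on the deformation and stability parameters.

The Hamiltonians are explicit polynomials, namely the spectral invariants of
one Lax matrix at each vertex. Our main result says that each of their level
sets meets each symplectic leaf in a Lagrangian subvariety. On the stable
locus, a regular level set is Zariski locally an open subset of a commutative
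algebraic group on which the flows are linear. We also quantize the
Hamiltonians, and we extend the main result to orthosymplectic quivers and
other reductions of a similar kind.}
\end{abstract}

{\footnotesize \tableofcontents}

\section{Main results.}

\subsection{Introduction.}
Let $Q$ be a finite quiver with vertex set $I$; loops and multiple arrows are
allowed. Let $\overline Q$ be its double, in which each arrow
$a:s(a)\to t(a)$ has an opposite arrow $a^*$. Put $\eps(a)=1$ for $a\in Q$ and
$\eps(a)=-1$ otherwise. Given complex vector spaces $V_i$, $i\in I$, with
dimension vector $\alpha$, the group $G=\prod_i GL(V_i)$ acts on the
symplectic vector space
$$
M=\bigoplus_{a\in\overline Q}\Hom(V_{s(a)},V_{t(a)}),\qquad
\om(x,x')=\sum_{a\in\overline Q}\eps(a)\tr(x'_a\,x_{a^*}).
$$
The moment map $\mu$ has components
$$
\mu_i=\sum_{t(a)=i}A_a,\qquad\text{where}\quad
A_a:=\eps(a)\,x_ax_{a^*}\in\End(V_{t(a)}).
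$$
For $\lambda\in\C^I$, and $\theta\in\Z^I$ with $\theta\cdot\alpha=0$, the {\em
quiver variety} is the quotient
$\M_{\lambda,\theta}(\alpha)=\mu^{-1}(\lambda)\git_\theta G$, taken with its
reduced structure. We abbreviate it to $\M$. It is a Poisson variety with
finitely many symplectic leaves, and the locus $\M^s$ of stable representations
is smooth and symplectic. The framed varieties of Nakajima \cite{Na} are
included, by adjoining one vertex as in \cite{CB}.

Quiver varieties have much in common with moduli spaces of Higgs bundles, and
the latter are integrable systems by a theorem of Hitchin \cite{Hi}. It has
therefore been expected that quiver varieties carry a fibration of Hitchin type
as well; see \cite{FR}, \cite{RS}. Integrable systems have been found for a
number of particular shapes of quivers. The Jordan quiver gives the
Calogero-Moser system \cite{KKS}, and framed cyclic quivers were treated by
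Chalykh and Silantyev \cite{CS}. Star-shaped quivers give Higgs bundles with
simple poles on $\Pp^1$, see Fisher and Rayan \cite{FR}. Poles of higher order
account for a larger class, by the work of Boalch \cite{Bo} and of Hiroe and
Yamakawa \cite{HY}. Rayan and Schaposnik \cite{RS} treat stars with loops at
the central vertex, under assumptions on the dimension vector.

In this paper we settle the question for all quivers. Choose numbers
$z_a\in\C$, $a\in\overline Q$, which are distinct for distinct arrows with the
same target. For each vertex $i$ put
\begin{equation}\label{lax}
\phi_i(z)=\sum_{t(a)=i}\frac{A_a}{z-z_a},\qquad
p_i(z)=\prod_{t(a)=i}(z-z_a).
\end{equation}
The polynomial $\det\bigl(y-p_i(z)\phi_i(z)\bigr)\in\C[y,z]$ is monic in $y$.
Its remaining coefficients are $G$-invariant homogeneous functions of positive
degree on $M$. Taken together for all $i$, they form the {\em spectral map}
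$\chi:M\to\C^N$. We use the same letter for the induced map on $\M$.

Recall that a subvariety of a symplectic variety of dimension $2n$ is {\em
isotropic} if the form vanishes on its smooth locus, and {\em Lagrangian} if in
addition it has pure dimension $n$. We count the empty set as Lagrangian.

\begin{theorem}[Complete integrability]\label{main}
For any $Q$, $\alpha$, $\lambda$ and $\theta$, the components of
$\chi:\M\to\C^N$ Poisson commute. Every fiber of $\chi$ meets every symplectic
leaf $S\subset\M$ in a Lagrangian subvariety of $S$. In particular, the closure
of $\chi(S)$ has dimension $\frac12\dim S$.
\end{theorem}

\begin{corr}\label{flat}
Let $S$ be a leaf of dimension $2n$, for instance a smooth connected Nakajima
variety with generic parameters. Then there are $n$ Poisson commuting regular
functions on $\M$ which define a flat morphism $S\to\C^n$ with Lagrangian
fibers.
\end{corr}

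Our second result says that the system is integrable in the algebraic sense
too. Call a point of $\M^s$ {\em regular} if $d\chi$ has rank
$\frac12\dim\M^s$ there. By Theorem~\ref{main} and generic smoothness, a
general fiber of $\chi|_{\M^s}$ consists of regular points.

\begin{theorem}[Linearization of the flows]\label{aci}
Let $m\in\M^s$ be a regular point. Then a Zariski neighborhood of $m$ in its
fiber is isomorphic to an open subset of a connected commutative algebraic
group. Under this isomorphism, the Hamiltonian vector fields of the components
of $\chi$ become translation invariant.
\end{theorem}

The group is a quotient of a product of generalized Jacobians, one for each
vertex. The fibers themselves need not be complete; indeed, $\M$ is affine when
$\theta=0$. The proof of Theorem~\ref{aci} occupies Section~\ref{aci.sec}.

\medskip
\noindent{\bf Example.} Let $Q$ have one vertex with a loop and a
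one-dimensional framing. A point is given by matrices $X,Y$, a column $u$ and a
row $v$, subject to $[X,Y]+uv=\lambda$. The Lax matrix is
$$
\phi(z)=\frac{XY}{z-z_1}-\frac{YX}{z-z_2}+\frac{uv}{z-z_3}.
$$
Its spectral invariants include the functions $\tr (XY)^k$, the trigonometric
Calogero-Moser Hamiltonians.

\begin{remark}
The commutativity of the invariants of a matrix of the form \eqref{lax} is
classical; this is the Garnier-Gaudin system, cf. \cite{AHP}, \cite{Be}. The
substance of Theorem~\ref{main} is that these invariants suffice. One may
picture $\chi$ as a Hitchin map for a nodal curve with rational components and
dual graph $Q$. Hitchin systems on nodal curves were studied by Nekrasov
\cite{Ne}. In our situation the rank of the bundle changes from one component
to the next, and the gluing maps are arbitrary linear maps. The spectral curves
may therefore be very degenerate, and we do not attempt to count independent
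Hamiltonians. We show instead that the fiber over zero is isotropic, and we
contract all other fibers to that one.
\end{remark}

\subsection{The null fiber.}\label{null.sub}
The proof uses very little about quivers, so we place it in a wider setting.
Let $t:E\to I$ be a map of finite sets. For each $i\in I$ let $G_i$ be a
reductive group, with a nondegenerate invariant symmetric form $(-,-)$ on its
Lie algebra $\g_i$. Put
$$
G=\prod_{i\in I}G_i,\qquad \wh G=\prod_{a\in E}G_{t(a)},
$$
and map $G$ diagonally to $\wh G$. Let $(M,\om)$ be a symplectic representation
of $\wh G$. Its moment map $\wh\mu=(A_a)_{a\in E}$ is defined by
$(\wh\mu(m),\xi)=\frac12\om(m,\xi m)$. The moment map $\mu$ for $G$ has
components $\mu_i=\sum_{t(a)=i}A_a$.

\begin{defn}
The representation $M$ is {\em admissible} if the set of points at which all
the $A_a$ are nilpotent is a finite union of $\wh G$-orbits.
\end{defn}

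Define $\phi_i$ and $p_i$ by \eqref{lax}. Let $\chi:M\to\C^N$ collect the
coefficients of the polynomials $P\bigl(p_i(z)\phi_i(z)\bigr)$, where $P$ runs
over a finite set of homogeneous generators of positive degree of
$\C[\g_i]^{G_i}$. Thus $\chi(m)=0$ if and only if $\phi_i(z)$ is nilpotent for
all $i$ and $z$.

\begin{theorem}\label{null}
If $M$ is admissible, then $\Lambda:=\mu^{-1}(0)\cap\chi^{-1}(0)$ is an
isotropic subvariety of $M$.
\end{theorem}

The proof is contained in Section~\ref{null.sec}. It adapts the method used by
Laumon \cite{La} and Ginzburg \cite{Gi} for the global nilpotent cone; see
\cite{BKV} for Higgs fields with poles. The use of a larger group with small
reductions to produce commuting functions goes back to Thimm \cite{Th}.

In the quiver case we take $E=\overline Q$, and $\wh G$ acts by
$x_a\mapsto g_ax_ag_{a^*}^{-1}$. In other words, the two ends of every edge are
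transformed independently. The moment map is $A_a=\eps(a)x_ax_{a^*}$, as above.
A pair $(x_a,x_{a^*})$ with nilpotent product is a nilpotent representation of
the cyclic quiver with two vertices. There are finitely many of these of given
dimension, up to isomorphism. Hence {\em $M$ is admissible for every quiver}.

There are other examples. An external direct sum of admissible representations
is admissible. The representation $V\otimes W$ of $O(V)\times Sp(W)$ is
admissible by the classification of Kraft and Procesi \cite{KP}. Consequently
the next result covers the reductions attached to all orthosymplectic quivers.

\begin{theorem}\label{general}
Let $M$ be admissible, and let $X=\mu^{-1}(0)\git G$, with its reduced
structure. Then the components of $\chi:X\to\C^N$ Poisson commute, and every
fiber of $\chi$ meets every symplectic leaf of $X$ in a Lagrangian subvariety.
\end{theorem}

This is proved in Subsection~\ref{general.sub}.

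\subsection{Quantization.}
We return to quivers. Let $\mathbb W$ be the Weyl algebra of $M$, filtered so
that $\gr\mathbb W=\C[M]$. The action of $\wh G$ gives an equivariant
homomorphism $\Phi:U(\Lie\wh G)\to\mathbb W$ which quantizes $\wh\mu$. For a
character $\lambda$ of $\g=\Lie G$, the quantized quiver variety is the
filtered algebra
$$
\A_\lambda=\bigl(\mathbb W\big/\,\mathbb W\cdot
\{\Phi(\xi)-\lambda(\xi)\mid\xi\in\g\}\bigr)^G.
$$
The algebra $\gr\A_\lambda$ is a quotient of the ring of invariant functions on
the scheme $\mu^{-1}(0)$. Thus a finitely generated $\A_\lambda$-module has an
associated variety in $\M_{0,0}$. The module is called {\em holonomic} if this
variety meets each leaf in an isotropic subvariety.

\begin{corr}\label{quant}
The components of $\chi$ lift to pairwise commuting elements
$H_1,\dots,H_N\in\A_\lambda$. For every $b\in\C^N$, the module
$\A_\lambda\big/\sum_j\A_\lambda(H_j-b_j)$ is holonomic.
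\end{corr}

Our method needs the group $\wh G$, and it says nothing about a symplectic
singularity which is not given as a reduction of the above kind. We leave the
following question open, even for quotients $V/\Gamma$ by finite subgroups
$\Gamma\subset Sp(V)$.

\begin{prob}
Does every conical symplectic singularity of dimension $2n$ carry $n$
algebraically independent regular functions which Poisson commute?
\end{prob}

\subsection{Proofs of Theorem~\ref{main} and its corollaries.}
We assume Theorems~\ref{null} and~\ref{general}, together with the three
elementary lemmas of Section~\ref{gen.sec}.

\begin{proof}[Proof of Theorem~\ref{main}]
The components of $\chi$ commute on $M$ by Lemma~\ref{commute}. They are
$G$-invariant, so they commute on $\M$.

By Theorem~\ref{null} we have $\dim\Lambda\le\frac12\dim M$. The components of
the map $(\mu,\chi)$ are homogeneous of positive degree. Therefore
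Lemma~\ref{contract} gives
\begin{equation}\label{bound}
\dim\bigl(\mu^{-1}(\lambda)\cap\chi^{-1}(b)\bigr)\le\tfrac12\dim M
\qquad\text{for all }\lambda\text{ and }b.
\end{equation}
The group $\overline G=G/\C^*$ acts freely on the stable points, and $\M^s$ has
pure dimension $\dim M-2\dim\overline G$. By \eqref{bound}, the fibers of
$\chi$ on $\M^s$ have dimension at most
$\frac12\dim M-\dim\overline G=\frac12\dim\M^s$. They are Lagrangian by
Lemma~\ref{lagr}. This proves the Theorem on the stable locus, for every
dimension vector.

The symplectic leaves of $\M$ are given by the stratification by representation
type \cite{BS}. A stratum $S$ consists of the polystable representations
$\bigoplus_j R_j^{\oplus e_j}$, where the $R_j$ are stable and pairwise
non-isomorphic, and the multiplicities $e_j$ and dimension vectors $\beta_j$
are prescribed. Taking direct sums gives a finite \'etale covering
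$$
\sigma:\ \wt S\longrightarrow S,\qquad
\wt S\subset\prod\nolimits_j\M^s_{\lambda,\theta}(\beta_j)\ \text{ open},
$$
and the symplectic form of $S$ pulls back to $\sum_je_j\om_j$, where $\om_j$ is
the form on the $j$-th factor. The polynomial $\det(y-p_i\phi_i)$ of a direct
sum is the product of the polynomials of the summands. A nonzero element of
$\C[y,z]$ has only finitely many divisors which are monic in $y$. Hence a fiber
of $\chi\circ\sigma$ is the intersection of $\wt S$ with a finite union of
products of fibers of the spectral maps of the factors. Each such product is
Lagrangian, by the case already treated.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{flat}]
The closure of $\chi(S)$ has dimension $n$, so a general linear projection
$\C^N\to\C^n$ is finite on it. The fibers of the composite map $S\to\C^n$ are
finite unions of fibers of $\chi|_S$, and so they are Lagrangian. A morphism of
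smooth varieties whose nonempty fibers have the expected dimension is flat.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{quant}]
We use the quantum Gaudin model \cite{FFR} in the form given in \cite{Ta},
\cite{MTV}: the coefficients of $\det(y-p_i\phi_i)$, regarded as polynomials in
the matrices $A_a$ with $t(a)=i$, are the principal symbols of pairwise
commuting $GL(V_i)$-invariant elements of
$\bigotimes_{t(a)=i}U(\mathfrak{gl}(V_i))$. The elements attached to different
vertices lie in different tensor factors of $U(\Lie\wh G)$, so they commute as
well. Their images under $\Phi$ belong to $\mathbb W^G$, and we let
$H_1,\dots,H_N$ be the resulting elements of $\A_\lambda$.

Give the module in the statement its quotient filtration. The associated graded
module is cyclic, and it is annihilated by all components of $\chi$. It is
therefore supported on $\chi^{-1}(0)\subset\M_{0,0}$, and
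Theorem~\ref{general} applies.
\end{proof}

\section{Generalities on commuting functions.}\label{gen.sec}

We keep the notation of Subsection~\ref{null.sub}.

\medskip
\noindent{\bf Convention.} Lie algebras are identified with their duals by the
chosen forms. Signs are fixed so that the Hamiltonian vector field of the
function $(\wh\mu,\xi)$ is $m\mapsto\xi m$. For a polynomial $F$ on
$\Lie\wh G$, the Hamiltonian vector field of $F\circ\wh\mu$ is then
\begin{equation}\label{ham}
m\longmapsto \nabla F(\wh\mu(m))\cdot m.
\end{equation}
We freely use the fact that a subvariety of an isotropic subvariety is
isotropic.

\begin{lemma}\label{commute}
The components of $\chi$ Poisson commute on $M$.
\end{lemma}

\begin{proof}
Functions attached to different vertices commute, since they are pulled back
from different factors of $\Lie\wh G$. Fix a vertex $i$, write $\phi=\phi_i$,
and let $P,P'$ be invariant polynomials on $\g_i$. For distinct points $z,w$
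other than the poles, put $\xi=\nabla P(\phi(z))$ and
$\eta=\nabla P'(\phi(w))$. Invariance gives $[\xi,\phi(z)]=[\eta,\phi(w)]=0$.
Up to sign, the bracket of $P(\phi(z))$ and $P'(\phi(w))$ equals
$$
\sum_{t(a)=i}\frac{(A_a,[\xi,\eta])}{(z-z_a)(w-z_a)}
=\frac{(\phi(z)-\phi(w),[\xi,\eta])}{w-z}=0 .
$$
Clearing denominators and comparing coefficients of $z$ and $w$ proves the
claim.
\end{proof}

\begin{lemma}\label{contract}
Let $W$ be an affine variety with a $\C^*$-action which contracts it to a point
$o$. Let $f:W\to\C^r$ be given by homogeneous functions of positive degrees.
Then $\dim f^{-1}(b)\le\dim f^{-1}(0)$ for all $b$.
\end{lemma}

\begin{proof}
Consider the points of $W$ at which the local dimension of the fiber exceeds
$\dim f^{-1}(0)$. They form a closed $\C^*$-stable subset which does not
contain $o$. Such a subset is empty.
\end{proof}

\begin{lemma}\label{lagr}
Let $(Y,\om)$ be a smooth connected symplectic variety of dimension $2n$. Let
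$f:Y\to\C^r$ be a morphism whose components Poisson commute and whose fibers
have dimension at most $n$. Then $\overline{f(Y)}$ has dimension $n$, and all
fibers of $f$ are Lagrangian.
\end{lemma}

\begin{proof}
At each point, the Hamiltonian vector fields of the components of $f$ span an
isotropic subspace, namely $(\Ker df)^\perp$. Hence $df$ has rank at most $n$.
It follows that $\dim\overline{f(Y)}\le n$, so every component of a fiber has
dimension at least $n$. By hypothesis, both inequalities are equalities. At a
point where the rank is $n$, the subspace $\Ker df$ is Lagrangian. By generic
smoothness, the general fiber is therefore Lagrangian.

Now let $Z$ be a component of an arbitrary fiber. The map $f$ factors through
the normalization $B$ of $\overline{f(Y)}$, and $Z$ is sent to a point
$b\in B$. The map $Y\to B$ is equidimensional and has normal target, so it is
universally open \cite[14.4.4]{EGA}. Choose a smooth pointed curve
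$(T,0)\to(B,b)$ such that the fibers over $T\setminus\{0\}$ are Lagrangian.
Since $Y\times_BT\to T$ is open, each irreducible component of $Y\times_BT$
dominates $T$. Let $W$ be the normalization of a component which contains
$Z\times\{0\}$. It has dimension $n+1$, and it contains a prime divisor $\wt Z$
which maps finitely onto $Z\times\{0\}$.

Let $\tau$ be a local coordinate on $T$ at $0$. The pull-back of $\om$ to $W$
vanishes on the general fiber of $\tau$, so $\om\wedge d\tau=0$ on the smooth
locus of $W$. Near a general point of $\wt Z$ we can write $\tau=u^k$, where
$u$ is an analytic local equation of $\wt Z$. Then $\om\wedge du=0$. Thus $\om$
vanishes on $\wt Z$, and hence on $Z$.
\end{proof}

\section{The null fiber.}\label{null.sec}

\subsection{The case of one vertex.}
In this subsection $K$ is a connected reductive group with Lie algebra
$\mathfrak k$, carrying a nondegenerate invariant form. Let $\PP$ be a
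conjugacy class of parabolic subalgebras of $\mathfrak k$. We identify
$T^*_\p\PP$ with the nilradical $\p^\perp$. The covector $x\in\p^\perp$ takes
the value $(x,\xi)$ on the tangent vector generated by $\xi\in\mathfrak k$.

Suppose that $Z$ is a smooth variety, and that $f:Z\to\PP$ and
$A:Z\to\mathfrak k$ are morphisms with $A(s)\in f(s)^\perp$ for all $s\in Z$.
Then we obtain a $1$-form $\langle A,df\rangle$ on $Z$. It turns out not to
depend on $f$ when $A$ stays in one orbit.

\begin{lemma}\label{liouville}
Assume that $A=\Ad(g)x$, where $x\in\mathfrak k$ is constant and $g:Z\to K$ is
a morphism. Then $\langle A,df\rangle=(x,g^{-1}dg)$.
\end{lemma}

\begin{proof}
We may assume that $Z$ is irreducible. Put $f'=g^{-1}\cdot f$, so that
$x\in f'(s)^\perp$ for all $s$. Differentiating $f=g\cdot f'$ gives
$$
\langle A,df\rangle=(x,g^{-1}dg)+\langle x,df'\rangle .
$$
Fix one value $\p_0$ of $f'$, and let $P_0\subset K$ be the corresponding
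parabolic subgroup. It has finitely many orbits on $\PP$, so $f'$ maps a dense
open subset of $Z$ into a single orbit. Every tangent vector to this orbit is
generated by some $\xi\in\p_0$. We have $(x,\xi)=0$, because
$x\in\p_0^\perp$. Hence $\langle x,df'\rangle=0$.
\end{proof}

\begin{prop}\label{residue}
Let $z_1,\dots,z_r\in\C$ be distinct, let $x_1,\dots,x_r\in\mathfrak k$, and
let $g_1,\dots,g_r:Z\to K$ be morphisms from a smooth variety. Put
$A_j=\Ad(g_j)x_j$. Assume that $\sum_jA_j=0$, and that
$$
\phi(s,z)=\sum_j\frac{A_j(s)}{z-z_j}
$$
is nilpotent for all $s\in Z$ and all $z\ne z_1,\dots,z_r$. Then
$\sum_j(x_j,g_j^{-1}dg_j)=0$.
\end{prop}

\begin{proof}
We may assume that $Z$ is irreducible, and we may replace it by any dense open
subset. There are finitely many nilpotent orbits, so $\phi$ maps a dense open
subset of $Z\times\Pp^1$ into a single orbit $\mathbb O$. The Jacobson-Morozov
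parabolic defines an equivariant morphism $x\mapsto\p(x)$ from $\mathbb O$ to a
conjugacy class $\PP$ of parabolic subalgebras, such that $x\in\p(x)^\perp$.
Composing it with $\phi$, we get a rational map
$$
f:Z\times\Pp^1\dashrightarrow\PP .
$$
The target is projective, so the indeterminacy locus has codimension at least
two. It therefore does not dominate $Z$. After shrinking $Z$, the map $f$ is a
morphism.

Fix $s\in Z$, and write $f_s=f(s,-)$. The $\mathfrak k$-valued form
$\phi(s,z)\,dz$ has at most simple poles at the points $z_j$, with residues
$A_j(s)$. It is regular at infinity, because $\sum_jA_j=0$. It takes values in
the subbundle $f_s^*T^*\PP\subset\mathfrak k\otimes\calo_{\Pp^1}$, since this
is a closed condition which holds on a dense subset of $Z\times\Pp^1$. Thus
$$
\phi(s,z)\,dz\in H^0\bigl(\Pp^1,\ f_s^*T^*\PP\otimes
\Omega^1_{\Pp^1}(z_1+\dots+z_r)\bigr).
$$
In particular $A_j(s)\in f_j(s)^\perp$, where $f_j=f(-,z_j)$.

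A tangent vector $v\in T_sZ$ gives a global section $\partial_vf$ of
$f_s^*T\PP$. Pairing it with $\phi(s,z)\,dz$, we obtain a rational $1$-form on
$\Pp^1$ which is regular away from the $z_j$. Its residue at $z_j$ is
$\langle A_j,df_j\rangle(v)$. The residue theorem yields
$\sum_j\langle A_j,df_j\rangle=0$. It remains to apply Lemma~\ref{liouville} to
each term.
\end{proof}

\subsection{Gluing the vertices.}

\begin{proof}[Proof of Theorem~\ref{null}]
At a point of $\Lambda$ all the elements $\phi_i(z)$ are nilpotent. So are the
residues $A_a$, which are limits of multiples of them. By admissibility,
$\Lambda$ is contained in finitely many orbits of the identity component
$\wh G^\circ$. Every irreducible component of $\Lambda$ therefore has a smooth
dense open subset $Z$ which lies in a single orbit $\wh G^\circ m_0$. It is
enough to show that $\om|_Z=0$.

We have $\om=d\vartheta$, where $\vartheta=\frac12\om(m,dm)$. Consider
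$$
Z'=\{g=(g_a)_{a\in E}\in\wh G^\circ\mid gm_0\in Z\}.
$$
The orbit map $Z'\to Z$ is smooth and surjective, so $Z'$ is a smooth variety.
The pull-back of $\vartheta$ to $Z'$ is
$$
\tfrac12\om(m_0,g^{-1}dg\cdot m_0)=(\wh\mu(m_0),g^{-1}dg)
=\sum_{i\in I}\ \sum_{t(a)=i}\bigl(A_a(m_0),g_a^{-1}dg_a\bigr).
$$
By equivariance, $A_a(gm_0)=\Ad(g_a)A_a(m_0)$. Since $gm_0\in\Lambda$, the
hypotheses of Proposition~\ref{residue} hold at each vertex $i$, with
$K=G_i^\circ$. Hence each inner sum vanishes. We conclude that
$\vartheta|_Z=0$, and so $\om|_Z=0$.
\end{proof}

\subsection{Passage to the symplectic leaves.}\label{general.sub}
We recall the structure of the reduction $X=\mu^{-1}(0)\git G$; see \cite{My}.
Partition $X$ according to the conjugacy class of the stabilizers of closed
orbits, and pass to connected components. The pieces are smooth, locally closed
and finite in number, and they are the symplectic leaves of $X$. For a leaf
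$S$, let $N_S\subset\mu^{-1}(0)$ be the union of the closed orbits lying over
$S$. Then $N_S$ is smooth, the map $q:N_S\to S$ is a surjective submersion, and
\begin{equation}\label{pull}
q^*\om_S=\om|_{N_S}.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{general}]
Commutativity follows from Lemma~\ref{commute}. For a leaf $S$, the preimage of
$S\cap\chi^{-1}(0)$ under $q$ is contained in $\Lambda$. By Theorem~\ref{null}
and \eqref{pull}, the subvariety $S\cap\chi^{-1}(0)$ is isotropic in $S$.

The closure $\overline S$ is a Poisson subvariety. It is thus a finite union of
leaves, each of dimension at most $\dim S$. Applying the previous paragraph to
each of them, we get
$$
\dim\bigl(\overline S\cap\chi^{-1}(0)\bigr)\le\tfrac12\dim S.
$$
Dilations of $M$ preserve closed orbits and their stabilizers. They therefore
preserve $\overline S$, and they contract it to the image of the origin. By
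Lemma~\ref{contract}, all fibers of $\chi|_S$ have dimension at most
$\frac12\dim S$. They are Lagrangian by Lemma~\ref{lagr}.
\end{proof}

\section{Spectral curves.}\label{aci.sec}

In this section we prove Theorem~\ref{aci}. For a single Lax matrix the method
is the standard one of \cite{AHP}, \cite{Be}, \cite{Mk}. We give the argument
in full, since our spectral curves may be reducible and non-reduced, and since
the gluing maps have to be carried along.

We discard the vertices with $V_i=0$. We may also assume that every remaining
vertex is the target of some arrow of $\overline Q$; otherwise $\M^s$ is empty
or a point.

\subsection{An action of generalized Jacobians.}
Put
$$
D_i=\infty+\sum_{t(a)=i}z_a,\qquad L_i=\Omega^1_{\Pp^1}(D_i).
$$
Note that $\deg L_i\ge0$. A {\em configuration} consists of the following data:
\begin{enumerate}
\item for each $i$, a vector bundle $\V_i$ of rank $\alpha_i$ on $\Pp^1$ and a
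map $\V_i\to\V_i\otimes L_i$, called the Higgs field;
\item for each $a\in\overline Q$, a linear map
$x_a:\V_{s(a)}|_{z_{a^*}}\to\V_{t(a)}|_{z_a}$.
\end{enumerate}
We require that the Higgs field of $\V_i$ have residue $\eps(a)x_ax_{a^*}$ at
$z_a$, and residue $-\lambda_i$ at infinity. A point of $\mu^{-1}(\lambda)$
defines a configuration with $\V_i=V_i\otimes\calo$ and with Higgs fields
$\phi_i(z)\,dz$. In this way the $G$-orbits in $\mu^{-1}(\lambda)$ correspond
bijectively to the isomorphism classes of configurations whose bundles are all
trivial.

Fix a regular point $m\in\M^s$, and let $\mathbf c$ be its configuration. Let
$\pi_i:\Sigma_i\to\Pp^1$ be the spectral curve of the $i$-th Higgs field. It is
cut out in the total space of $L_i$ by the characteristic polynomial, so it
depends only on $\chi(m)$, and
$$
\pi_{i*}\calo_{\Sigma_i}=\bigoplus_{0\le k<\alpha_i}L_i^{-k}.
$$
Put $R_i=\pi_i^{-1}(D_i)$. Since $\deg L_i\ge0$, we have
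$H^0(\Sigma_i,\calo(-R_i))=0$. Line bundles on $\Sigma_i$ trivialized along
$R_i$ therefore have no automorphisms. They are classified by a smooth
commutative group scheme, which carries a universal family
\cite[Chapter~8]{BLR}. Let $J_i$ be its identity component, and put
$J=\prod_iJ_i$. We have
\begin{equation}\label{lie}
\Lie J_i=H^1(\Sigma_i,\calo(-R_i))
=\bigoplus_{0\le k<\alpha_i}H^1\bigl(\Pp^1,L_i^{-k}(-D_i)\bigr).
\end{equation}

The group $J$ acts on the isomorphism classes of configurations with spectral
curves $\Sigma_i$. Indeed, by the Cayley-Hamilton theorem, we can write
$\V_i=\pi_{i*}\F_i$ for a coherent sheaf $\F_i$ on $\Sigma_i$. An element
$\N=(\N_i)\in J$ replaces $\F_i$ by $\F_i\otimes\N_i$. The bundle $\N_i$ is
trivial locally over $\Pp^1$, so the result is again a Higgs bundle with the
same characteristic polynomial. The trivialization along $R_i$ identifies the
old and the new fibers at the points of $D_i$, compatibly with the residues. We
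use these identifications to transport the maps $x_a$.

Let $U\subset J$ be the open set of those $\N$ for which $\N\cdot\mathbf c$ has
trivial bundles and defines a $\theta$-stable representation. It contains the
identity. The construction works in families, so it gives a morphism
$$
\psi:U\longrightarrow\M^s\cap\chi^{-1}(\chi(m)),\qquad
\N\longmapsto\N\cdot\mathbf c .
$$
The stabilizer $J_0$ of the class of $\mathbf c$ equals $\psi^{-1}(m)$. It is a
locally closed subgroup of $J$, hence a closed one. The set $U$ is
$J_0$-stable, and the nonempty fibers of $\psi$ are exactly the cosets of $J_0$
in $U$. Thus $\psi$ induces an injective morphism $\overline\psi$ on the open
subset $U/J_0$ of the commutative group $J/J_0$.

\subsection{The infinitesimal action and the end of the proof.}
Over $\Pp^1\setminus D_i$, trivialize $L_i$ by $dz$. Let $\zeta$ be the
resulting fiber coordinate; it acts on $\V_i$ as $\phi_i(z)$. For $c\notin D_i$
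and $0\le k<\alpha_i$, let $\nu_{i,c,k}\in\Lie J_i$ be the class of the
principal part $\zeta^k/(z-c)$ along $\pi_i^{-1}(c)$. On the other hand,
consider the Hamiltonian
$$
H_{i,c,k}=\frac1{k+1}\tr\phi_i(c)^{k+1}.
$$
By Newton's identities, the functions $H_{i,c,k}$ generate the same algebra as
the components of $\chi$.

\begin{lemma}\label{flow}
The differential of $\psi$ takes the invariant vector field $\nu_{i,c,k}$ to
the Hamiltonian vector field of $H_{i,c,k}$, up to a sign which depends only on
the conventions in \eqref{lie}.
\end{lemma}

\begin{proof}
Since $\psi$ is an orbit map, it is enough to compute the first-order action of
$\nu_{i,c,k}$ on an arbitrary configuration with trivial bundles. We work over
$\C[\delta]/(\delta^2)$. The bundles at the other vertices do not change. The
new bundle at $i$ is a sheaf of rational sections of $V_i\otimes\calo[\delta]$.
It agrees with $V_i\otimes\calo[\delta]$ away from $c$, in particular along
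$D_i$, and near $c$ it is the image of $V_i\otimes\calo[\delta]$ under
$$
1+\delta\,\frac{\phi_i(z)^k}{z-c}.
$$
The difference quotient $(\phi_i(z)^k-\phi_i(c)^k)/(z-c)$ is regular at $c$.
Hence the matrix
$$
\gamma_i(z)=1+\delta\,\frac{\phi_i(c)^k}{z-c}
$$
is a global trivialization of the new bundle. Put $\gamma_j=1$ for $j\ne i$. In
these trivializations the gluing maps become
$$
\gamma_{t(a)}(z_a)^{-1}\;x_a\;\gamma_{s(a)}(z_{a^*}).
$$
This is the infinitesimal action on $M$ of the element $\xi\in\Lie\wh G$ with
components
$$
\xi_a=\frac{\phi_i(c)^k}{c-z_a}\quad\text{if }t(a)=i,\qquad
\xi_a=0\quad\text{otherwise}.
$$
But $\xi_a$ is the gradient of $H_{i,c,k}$ with respect to $A_a$. The claim now
follows from \eqref{ham}, because the Hamiltonian vector field of an invariant
function descends to its Hamiltonian vector field on the reduction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{aci}]
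Write $\dim\M^s=2n$, and let $Y$ be the fiber of $\chi|_{\M^s}$ through $m$. By
Theorem~\ref{main}, it has pure dimension $n$. As $m$ is regular, $Y$ is smooth
at $m$, and $T_mY$ is spanned by the Hamiltonian vector fields of the functions
$H_{i,c,k}$.

By Lemma~\ref{flow}, the differential of $\overline\psi:U/J_0\to Y$ is
surjective at the identity. Since $\overline\psi$ is injective, we also have
$\dim J/J_0\le n$. Thus $\overline\psi$ is \'etale near the identity. An
injective \'etale morphism of complex varieties is an open immersion. So
$\overline\psi$ identifies a neighborhood of the identity in $J/J_0$ with a
neighborhood of $m$ in $Y$.

By Lemma~\ref{flow} again, the vector fields of the functions $H_{i,c,k}$
correspond to invariant vector fields on $J/J_0$. Each component of $\chi$ is a
polynomial in these functions, which are constant on $Y$. Its Hamiltonian
vector field along $Y$ is therefore a linear combination of theirs with
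constant coefficients, and it is invariant as well.
\end{proof}

\end{document}
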